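\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Ar}{\mathcal A_{\mathrm{F,R}}}
\newcommand{\Ad}{\mathcal A_{\mathrm D}}
\newcommand{\HD}{H_{\mathrm D}}
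\newcommand{\jf}{j_{\mathrm F}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\dom}{\mathrm{Dom}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{The Unruh effect at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a uniformly accelerated two-level detector, coupled to a scalar
field, returns to equilibrium at the Unruh temperature for every nonzero
coupling constant, every energy gap and every nonzero smooth, compactly
supported coupling function. If the field starts in the Minkowski vacuum or in
a coherent excitation of it, the convergence is exponential. This removes both
hypotheses of a theorem of De Bi\`evre and Merkli, weak coupling and the Fermi
Golden Rule condition. For a monopole detector with any finite number of
levels, the same holds if and only if its Hamiltonian and its monopole moment
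have no nontrivial common invariant subspace. The proof uses no small
parameter.
\end{abstract}

\section{Introduction}

According to Unruh \cite{U}, a detector that moves through the Minkowski vacuum
with constant proper acceleration $a$ responds as it would to a heat bath at
inverse temperature $\beta=2\pi/a$ (we set $\hbar=c=k_{\mathrm B}=1$). Sewell
\cite{Se} traced this temperature to the Bisognano--Wichmann theorem \cite{BW},
by which the vacuum is a KMS state for the boosts of a wedge. That theorem
concerns the field alone. Whether a detector actually comes to equilibrium with
the field is a question about the coupled dynamics.

De Bi\`evre and Merkli \cite{DM} answered it for the two-level detector of
Unruh and Wald \cite{UW}, under two hypotheses. The first is the Fermi Golden
Rule condition: the spectral density of the coupling must not vanish at the
energy gap $E$ of the detector. The second is that the coupling constant
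satisfies $0<|\lambda|<\lambda_0$, for some small $\lambda_0$ depending on the
other parameters. They then obtain, for every initial density matrix $\varrho$
and every observable $A$ of the detector and of the field in the wedge,
\begin{equation}\label{eq:intro}
\lim_{\sigma\to\infty}\Tr\varrho\,\alpha^\lambda_\sigma(A)=\omega_\lambda(A).
\end{equation}
Here $\alpha^\lambda_\sigma$ is the coupled evolution in proper time and
$\omega_\lambda$ is its KMS state at the Unruh temperature.

The state $\omega_\lambda$ exists for all $\lambda$. The purpose of this paper
is to prove that (\ref{eq:intro}) holds for \emph{all} $\lambda\neq0$ and
\emph{all} $E>0$, with an exponential rate for the usual initial states. We
also determine which $n$-level monopole detectors have this property. The only
obstruction is the evident one, a nontrivial matrix that commutes both with the
detector Hamiltonian and with the monopole moment. The result extends to
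several monopoles with independent form factors, and so to arrays of detectors.

The proof in \cite{DM} belongs to the spectral theory of return to equilibrium
developed in \cite{JP1,BFS,DJ,FM}; see \cite{DJP2} for a recent survey. That
theory is perturbative in $\lambda$. For later work on the asymptotic state of
accelerated detectors we refer to \cite{Mou,PV} and the references there. The
two results closest to ours concern a finite system in a thermal Bose field.
M\o ller \cite{Mo} uses Mourre theory, at arbitrary coupling, to study the point
spectrum of the Liouvillean and to exclude singular continuous spectrum. He
lists uniqueness of the invariant normal state, ergodicity and mixing among the
problems for such systems. K\"onenberg, Merkli and Song \cite{KMS} prove return
to equilibrium for the spin-boson model at arbitrary coupling, under an
infrared condition, provided the tunneling term is small enough. In the present
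model this would mean that $E$ is small, depending on $\lambda$. For a
\emph{classical} particle in a heat bath, mixing at all couplings is a theorem
of Jak\v si\'c and Pillet \cite{JP2}.

Our argument has two parts. In the first we apply the complex deformation of
\cite{JP1,DM}, but make no attempt to locate resonances. We show that the
deformed propagator $T(t)$ satisfies
$\|T(t)\|_{\rm ess}\le\e^{-\theta t}\|T(t)\|$ at any coupling. This is an
analogue of the HVZ theorem for massive bosons \cite{DG}, and it is proved by
approximation with finitely many modes, an idea going back to \cite{GJ}. It
implies that the observables which evolve quasi-periodically form a
finite-dimensional algebra. In the second part we show that this algebra is
trivial, starting from the fact that it commutes with both the incoming and the
outgoing field. Asymptotic fields are a classical tool \cite{HK,DG}, and
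scattering theory was applied to return to equilibrium in \cite{Ro}. Our
criterion resembles those of Spohn \cite{Sp} and Frigerio \cite{Fr} for Markov
semigroups, but here there is no Markov approximation.

Section \ref{s:model} contains the model and the theorem. In Section
\ref{s:proof} the theorem is reduced to three statements. The two spectral ones
are proved in Section \ref{s:spec}, and the one on the rate of convergence in
Section \ref{s:rate}.

\section{The model and the result}\label{s:model}

The model is that of \cite{DM}, with any finite number of levels and of
monopoles. Scalar products are antilinear in the first argument.

\subsection{The free field}

Consider the Klein--Gordon field of mass $m\ge0$ in $d\ge1$ space dimensions,
with $d\ge2$ if $m=0$. Parametrize the mass shell by the rapidity $\varkappa$
and the transverse momentum $k_\perp\in\R^{d-1}$:
$$
k^0=\omega_\perp\cosh\varkappa,\qquad k^1=\omega_\perp\sinh\varkappa,\qquad
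\omega_\perp=(|k_\perp|^2+m^2)^{1/2}.
$$
The one-particle space is $\fh=L^2(\R,\dd\varkappa;\fk)$, where
$\fk=L^2(\R^{d-1})$ (and $\fk=\C$ if $d=1$). Let $\cF=\cF(\fh)$ be the
symmetric Fock space, $|0\rangle$ its vacuum and $N$ the number operator. We put
$$
\varphi(f)=2^{-1/2}\big(a^\dagger(f)+a(f)\big),\qquad W(f)=\e^{\I\varphi(f)},
$$
so that $[\varphi(f),\varphi(f')]=\I\,\im\langle f,f'\rangle$. The field smeared
with a real Schwartz function $F$ on spacetime is $Q[F]=\varphi(f_F)$, where
$$
f_F(\varkappa,k_\perp)=(2\pi)^{-d/2}\int\dd x\,F(x)\,
\e^{\I(k^0x^0-k^1x^1-k_\perp\cdot x_\perp)}.
$$

The detector follows the worldline $a^{-1}(\sinh a\sigma,\cosh a\sigma,0)$,
which is an orbit of the boosts of the wedge $W_{\mathrm R}=\{x^1>|x^0|\}$.
These boosts act on $\fh$ as translations,
$$
(u_tf)(\varkappa)=f(\varkappa-t),\qquad u_t=\e^{\I tK},\quad
K=\I\partial_\varkappa,
$$
and their generator on $\cF$ is $L_{\mathrm F}=\dd\Gamma(K)$. Let $\fr$ be the
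closure of the real-linear space $\{f_F: F\in C_0^\infty(W_{\mathrm R};\R)\}$.
It is invariant under $u_t$. The algebra of the wedge is
$\Ar=\{W(f):f\in\fr\}''$.

The Bisognano--Wichmann theorem (\cite{BW}; see \cite[Theorem 3.1]{DM}) says
that $|0\rangle$ is cyclic and separating for $\Ar$, with modular operator
$\e^{-2\pi L_{\mathrm F}}$ and modular conjugation $J_{\mathrm F}=\Gamma(\jf)$.
In our variables
$(\jf f)(\varkappa,k_\perp)=\overline{f(\varkappa,-k_\perp)}$. In particular,
\begin{equation}\label{eq:bw}
\e^{-\pi K}f=\jf f,\qquad \im\langle f,\jf f'\rangle=0\qquad(f,f'\in\fr).
\end{equation}
The algebra $\Ar$ is a factor, since its centre is fixed by the modular group
and $\ker L_{\mathrm F}=\C|0\rangle$.

\subsection{The free detector}

The detector Hamiltonian $\HD$ is a real diagonal $n\times n$ matrix. We
identify a matrix $B$ with $B\otimes\one$ acting on
$\cH_{\mathrm D}=\C^n\otimes\C^n$, and write $\Ad$ for the algebra of these
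operators. Every state of the detector, pure or mixed, is then given by a
vector. The Gibbs state at $\beta=2\pi/a$ corresponds to the unit vector
$\Psi_{\mathrm D}$ proportional to $\sum_l\e^{-\beta\HD/2}e_l\otimes e_l$, where
$(e_l)$ is the standard basis. We set
$$
L_{\mathrm D}=\HD\otimes\one-\one\otimes\HD,\qquad
J_{\mathrm D}(\eta\otimes\eta')=\overline{\eta'}\otimes\overline\eta .
$$

\subsection{The coupled field-detector system}

The joint system is described by
$$
\cH=\cH_{\mathrm D}\otimes\cF,\qquad \cA=\Ad\otimes\Ar,\qquad
L_0=L_{\mathrm D}+aL_{\mathrm F}.
$$
The vector $\Psi_0=\Psi_{\mathrm D}\otimes|0\rangle\in\ker L_0$ is cyclic and
separating for $\cA$, with modular conjugation
$J=J_{\mathrm D}\otimes J_{\mathrm F}$.

Let $G_1,\dots,G_r$ be Hermitian $n\times n$ matrices, the monopole moments.
Let $\rho_1,\dots,\rho_r$ be real functions in
$C_0^\infty((-1/a,\infty)\times\R^{d-1})$, and put
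$h_j(x^1,x_\perp)=ax^1\rho_j(x^1-1/a,x_\perp)$. The interaction couples $G_j$
to the time-zero field smeared with $h_j$:
\begin{equation}\label{eq:I}
I=\sum_{j=1}^rG_j\otimes\varphi(g_j),\qquad
g_j(\varkappa,k_\perp)=\widehat{h_j}(\omega_\perp\sinh\varkappa,k_\perp),
\end{equation}
where $\widehat{h_j}$ is the unitary Fourier transform of $h_j$. Smoothing
$\delta(x^0)h_j$ in time shows that $g_j\in\fr$. The detector of \cite{DM} is
the case
\begin{equation}\label{eq:twolevel}
n=2,\quad r=1,\quad \HD=\begin{pmatrix}E&0\\0&0\end{pmatrix},\quad
G_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad E>0.
\end{equation}

The dynamics and its equilibrium state are provided by the theory of unbounded
perturbations of KMS states \cite{DJP}. We quote the outcome; see
\cite[Proposition 2.1, Lemma 3.3, Proposition 3.4]{DM}, and \cite{DJ,Mo} for
general linear couplings.

\begin{proposition}\label{prop:known}
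For every $\lambda\in\R$ the operator $L_\lambda=L_0+\lambda(I-JIJ)$ is
essentially self-adjoint on $\dom(L_0)\cap\dom(I)\cap\dom(JIJ)$, and
$\alpha^\lambda_\sigma(A)=\e^{\I\sigma L_\lambda}A\e^{-\I\sigma L_\lambda}$
defines a group of automorphisms of $\cA$. The unit vector $\Psi_\lambda$
proportional to $\e^{-\beta(L_0+\lambda I)/2}\Psi_0$ is well defined, is cyclic
and separating for $\cA$, and satisfies $L_\lambda\Psi_\lambda=0$. The state
$\omega_\lambda=\langle\Psi_\lambda,\,\cdot\,\Psi_\lambda\rangle$ is KMS for
$\alpha^\lambda$ at $\beta=2\pi/a$.
\end{proposition}

\subsection{The result}

We shall see in Lemma \ref{lem:decay} that $g_j$ decays exponentially in
$\varkappa$. Hence
$$
\widetilde g_j(\nu)=\int_\R\dd\varkappa\ \e^{\I\nu\varkappa}g_j(\varkappa,\cdot)
$$
is a continuous function of $\nu\in\R$ with values in $\fk$. We call the form
factors \emph{independent} if
\begin{equation}\label{eq:indep}
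\widetilde g_1(\nu),\dots,\widetilde g_r(\nu)\
\mbox{ are linearly independent for at least one }\nu\in\R.
\end{equation}
For a single monopole this says only that $\rho_1$ is not identically zero.

Let $\cA_0$ be the span of the operators $B\otimes\e^{\I Q[F]}$ with $B\in\Ad$
and $F\in C_0^\infty(W_{\mathrm R};\R)$. It is a strongly dense $*$-subalgebra
of $\cA$. Let $\cE$ be the span of the vectors
$\eta\otimes\e^{\I Q[F]}|0\rangle$, with $\eta\in\cH_{\mathrm D}$ and $F$ any
real Schwartz function. It is dense in $\cH$. The choice $F=0$ gives an
arbitrary state of the detector together with the Minkowski vacuum.

\begin{theorem}\label{thm:main}
Let $a>0$ and $\lambda\in\R\setminus\{0\}$ be arbitrary, and assume
(\ref{eq:indep}). The following statements are equivalent.
\begin{enumerate}
\item[(i)] Every matrix that commutes with $\HD,G_1,\dots,G_r$ is a multiple of
the identity.
\item[(ii)] The spectrum of $L_\lambda$ on the orthogonal complement of
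$\Psi_\lambda$ is purely absolutely continuous.
\item[(iii)] For all density matrices $\varrho$ on $\cH$ and all $A\in\cA$,
$$
\lim_{\sigma\to\infty}\Tr\varrho\,\alpha^\lambda_\sigma(A)=\omega_\lambda(A).
$$
\item[(iv)] There is a $\gamma>0$ such that, for all unit vectors $\psi\in\cE$
and all $A\in\cA_0$,
$$
\big|\langle\psi,\alpha^\lambda_\sigma(A)\psi\rangle-\omega_\lambda(A)\big|
\le C_{\psi,A}\,\e^{-\gamma\sigma}\qquad(\sigma\ge0).
$$
\end{enumerate}
\end{theorem}

The matrices (\ref{eq:twolevel}) satisfy (i). This gives the result announced
in the introduction.

\begin{corollary}\label{cor:two}
For the two-level detector (\ref{eq:twolevel}), statements (ii), (iii) and (iv)
hold for all $a>0$, all $E>0$, all $\rho_1\not\equiv0$ and all $\lambda\ne0$.
\end{corollary}

{\it Remarks.} 1) For $B\in\Ad$ and small $\lambda$ one has
$\omega_\lambda(B)=\Tr(\e^{-\beta\HD}B)/\Tr\e^{-\beta\HD}+O(\lambda^2)$; see
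\cite[Section 2.5]{DM}. This is a property of the equilibrium state alone, so
the asymptotic Gibbs formula of \cite{DM} holds without the Golden Rule
condition. For large $\lambda$ the reduced state need not be close to the Gibbs
state of $\HD$. The Unruh temperature is nevertheless exact: by (iii), the
late-time correlations
$\Tr\varrho\,\alpha^\lambda_\sigma(A)\alpha^\lambda_{\sigma+s}(A')$ converge to
$\omega_\lambda(A\alpha^\lambda_s(A'))$, which obeys the KMS condition at
$\beta=2\pi/a$.

2) The constant in (iv) has to depend on $\psi$, because
$\|\alpha^\lambda_\sigma(A)-\omega_\lambda(A)\|$ does not depend on $\sigma$.
The rate $\gamma$ comes from a compactness argument, and we obtain no explicit
lower bound for it.

3) Beyond Proposition \ref{prop:known}, the proof uses only that the free field
evolves by translations on some $L^2(\R;\fk)$, the modular structure
(\ref{eq:bw}), and Lemma \ref{lem:decay}. The same structure is present for a
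Bose field at any positive temperature in the representation of \cite{JP1},
with $\varkappa$ Fourier conjugate to the frequency, if the form factors
satisfy the analyticity condition used there. The proof therefore also gives
return to equilibrium for the spin-boson model with such a form factor, for
every nonzero coupling and every nonzero tunneling term.

\subsection{The independence condition}

The Golden Rule condition of \cite{DM} reads $\widetilde g_1(-E/a)\ne0$. It
prescribes the frequency, whereas (\ref{eq:indep}) does not, and it can fail
even for $\rho_1\ge0$. For $d=1$, for example, $\widetilde g_1(\nu)$ is a
constant multiple of
$\e^{\pi\nu/2}\int\dd x\,h_1(x)\mathsf K_{\I\nu}(mx)$. The Macdonald function
$\mathsf K_{\I\nu}(m/a)$ is real and changes sign as $\nu$ varies, so
$\widetilde g_1$ has real zeros when $\rho_1$ is concentrated near the origin.
Corollary \ref{cor:two} covers the corresponding gaps.

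For an example with $r>1$, let $d\ge2$ and place $r$ two-level detectors side by
side: $\rho_j(x^1,x_\perp)=\rho(x^1,x_\perp-y_j)$, with $\rho\not\equiv0$ and
distinct $y_j$. Then
$\widetilde g_j(\nu)=\e^{-\I k_\perp\cdot y_j}\widetilde g(\nu)$, where $g$ is
the form factor of $\rho$. A nontrivial combination of these exponentials
vanishes only on a null set, so (\ref{eq:indep}) holds. So does (i), because
$G_j$ and $[\HD,G_j]$ generate the algebra of the $j$-th detector. The array
therefore thermalizes for every $\lambda\neq0$, even if all gaps are equal.

For $r\ge2$ we do not know whether (\ref{eq:indep}) can be weakened to linear
independence of the $\rho_j$. Theorem \ref{thm:finite} and Proposition
\ref{prop:rate} below hold without it.

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

\subsection{Strategy}

We use the Rindler time $t=a\sigma$, and absorb $1/a$ into $\HD$ and
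$\lambda/a$ into the $g_j$. This changes neither (i) nor (\ref{eq:indep}).
Dropping the index $\lambda$, we write $\alpha_t$, $\Psi$, $\omega$ and
$$
L=L_0+V,\qquad L_0=L_{\mathrm D}+L_{\mathrm F},
$$
\begin{equation}\label{eq:V}
V=\sum_{j=1}^r\Big(G_j\otimes\one\otimes\varphi(g_j)
-\one\otimes\overline{G_j}\otimes\varphi(\jf g_j)\Big).
\end{equation}
Fix $\theta\in(0,1/2)$ and define
$$
\|f\|_\theta=\|\e^{\theta|\varkappa|}f\|,\qquad
\fh_\theta=\{f\in\fh:\|f\|_\theta<\infty\},\qquad \fr_\theta=\fr\cap\fh_\theta .
$$
Both spaces are invariant under $u_t$, and $\fh_\theta$ is invariant under
$\jf$.

\begin{lemma}\label{lem:decay}
The functions $g_j$ and $f_F$, for $F$ Schwartz, belong to $\fh_\theta$. In
particular $\fr_\theta$ is dense in $\fr$. Moreover,
\begin{equation}\label{eq:corr}
|\langle f,u_tf'\rangle|\le\e^{-\theta|t|}\|f\|_\theta\|f'\|_\theta
\qquad(f,f'\in\fh_\theta).
\end{equation}
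\end{lemma}

{\it Proof.} We argue as in \cite[Lemma 4.1]{DM}. Each of these functions is
bounded by $C_p(1+\omega_\perp\cosh\varkappa)^{-p}$ for every $p$. Its squared
norm in $\fk$ is therefore at most $C/\cosh\varkappa$: for $d\ge2$ use
$\omega_\perp\ge|k_\perp|$ and rescale $k_\perp$, and for $d=1$ use $m>0$. This
suffices because $2\theta<1$. The bound (\ref{eq:corr}) follows from
$|t|\le|\varkappa|+|\varkappa-t|$. \qed

Let $P$ be the projection onto the closed span of the eigenvectors of $L$. The
theorem rests on the following three results.

\begin{theorem}\label{thm:finite}
The projection $P$ has finite rank, and the spectrum of $L$ on
$\mathrm{Ran}(\one-P)$ is purely absolutely continuous.
\end{theorem}

\begin{theorem}\label{thm:simple}
If (\ref{eq:indep}) and (i) hold, then $\mathrm{Ran}\,P=\C\Psi$.
\end{theorem}

\begin{proposition}\label{prop:rate}
There is a $\gamma>0$ with the following property. If $\psi\in\cE$,
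$A\in\cA_0$, and $\langle\psi,\alpha_t(A)\psi\rangle$ has a limit as
$t\to\infty$, then it differs from this limit by $O(\e^{-\gamma t})$.
\end{proposition}

\subsection{Reduction to the three results}

Theorems \ref{thm:finite} and \ref{thm:simple} show that (i) implies (ii).

That (ii) implies (iii) is standard \cite[Lemma 3.6]{DM}. For $B'\in\cA'$ the
vector $\alpha_t(A)B'\Psi=B'\e^{\I tL}A\Psi$ tends weakly to $\omega(A)B'\Psi$,
by the Riemann--Lebesgue lemma. Since $\cA'\Psi$ is dense and $\alpha_t(A)$ is
uniformly bounded, $\alpha_t(A)\to\omega(A)\one$ ultraweakly.

By Proposition \ref{prop:rate}, (iii) implies (iv).

Finally, suppose that (i) fails. Then some projection $B\in\Ad$ other than $0$
and $\one$ commutes with $\HD$ and all the $G_j$, hence with $L$. The function
$\langle\psi,\alpha_t(B)\psi\rangle$ is constant in $t$, and it equals $0$ or
$1$ for suitable $\psi=\eta\otimes|0\rangle$. So (iv) fails. \qed

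\section{Spectral analysis of $L$}\label{s:spec}

\subsection{Spectral deformation}\label{s:deform}

We will deform two different evolutions, that of vectors and, in Section
\ref{s:rate}, that of observables. The setting of this subsection covers both.

Let $\cK$ be a finite-dimensional Hilbert space, and let $\fg$ be either $\fh$
or $\fh\oplus\fh$. The translations $u_t$ and the space $\fg_\theta$ are defined
componentwise. On $\cK\otimes\cF(\fg)$ introduce the norms
$$
\|\psi\|_R=\|\Gamma(R\e^{\theta|\varkappa|})\psi\|,\qquad R\ge1,
$$
and let $\cD$ be the Fr\'echet space of vectors for which all of them are
finite. Let $a^\#$ stand for $a$ or $a^\dagger$. For $f_l\in\fg_\theta$,
\begin{equation}\label{eq:Nbound}
\|a^\#(f_1)\cdots a^\#(f_k)\psi\|_R\le
(2R)^k\sqrt{k!}\ \|f_1\|_\theta\cdots\|f_k\|_\theta\,\|\psi\|_{2R}.
\end{equation}
To see this, commute $\Gamma(R\e^{\theta|\varkappa|})$ to the right, which
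multiplies each $f_l$ by $(R\e^{\theta|\varkappa|})^{\pm1}$. Then use the usual
number operator bound and $(N+1)\cdots(N+k)\le k!\,2^{N+k}$. By
(\ref{eq:Nbound}), $W(f)$ maps $\cD$ continuously into itself for
$f\in\fg_\theta$. Being dense and invariant under all $W(sf)$, the space $\cD$
is a core for $\varphi(f)$.

By a \emph{linear coupling} we mean a finite sum $\Phi$ of operators
$B\otimes a^\#(f)$ with $B\in\cB(\cK)$ and $f\in\fg_\theta$. It need not be
symmetric. Given a linear coupling and a Hermitian $M\in\cB(\cK)$, put
$U_0(t)=\e^{\I tM}\otimes\Gamma(u_t)$, $\Phi(s)=U_0(-s)\Phi U_0(s)$ and
\begin{equation}\label{eq:dyson}
U(t)=U_0(t)\sum_{k\ge0}\I^k\int_0^t\dd s_k\cdots\int_0^{s_2}\dd s_1\
\Phi(s_k)\cdots\Phi(s_1).
\end{equation}
We have $\|u_tf\|_\theta\le\e^{\theta|t|}\|f\|_\theta$ and
$\|U_0(t)\psi\|_R\le\|\psi\|_{R\e^{\theta|t|}}$. So by (\ref{eq:Nbound}) the
series converges on $\cD$, locally uniformly in $t$, and defines a group of
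continuous operators on $\cD$. For $\psi\in\cD$ the vector $U_0(-t)U(t)\psi$ is
continuously differentiable in $\cD$, and
\begin{equation}\label{eq:intpic}
\frac{\dd}{\dd t}U_0(-t)U(t)\psi=\I\Phi(t)\,U_0(-t)U(t)\psi .
\end{equation}

The deformation is $Z=\Gamma(\e^{-\theta\varkappa})$. Both $Z$ and $Z^{-1}$ map
$\cD$ continuously onto dense subspaces of $\cK\otimes\cF(\fg)$, and
$\langle\chi,\psi\rangle=\langle Z^{-1}\chi,Z\psi\rangle$ on $\cD$. We write
$\|T\|_{\rm ess}$ for the distance from $T$ to the compact operators.

\begin{lemma}\label{lem:ess}
For every $t>0$ there is a bounded operator $T(t)$ such that $ZU(t)=T(t)Z$ on
$\cD$. It satisfies
\begin{equation}\label{eq:ess}
\|T(t)\|_{\rm ess}\le\e^{-\theta t}\,\|T(t)\|.
\end{equation}
\end{lemma}

{\it Proof.} On $\cD$ we have $ZU_0(s)=\e^{-\theta sN}U_0(s)Z$ and
$$
Za^\dagger(f)=a^\dagger(\e^{-\theta\varkappa}f)Z,\qquad
Za(f)=a(\e^{\theta\varkappa}f)Z.
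$$
Let $\Phi_\theta$ be obtained from $\Phi$ by these substitutions, and let
$\Phi_\theta(s)=U_0(-s)\Phi_\theta U_0(s)$. This is a finite sum
$\sum_lB_l(s)\otimes a^\#(f_l(s))$, where $B_l:[0,t]\to\cB(\cK)$ and
$f_l:[0,t]\to\fg$ are continuous. Moving $Z$ through (\ref{eq:dyson}) gives
$ZU(t)=U_0(t)YZ$, with
\begin{multline}\label{eq:Y}
Y=\sum_{k\ge0}\I^k\int_{0<s_1<\dots<s_k<t}\dd^ks\ \
\e^{-\theta(t-s_k)N}\,\Phi_\theta(s_k)\,\e^{-\theta(s_k-s_{k-1})N}\\
\cdots\,\Phi_\theta(s_1)\,\e^{-\theta s_1N}.
\end{multline}
For $0<s\le t$ we have $\|a^\#(f)\e^{-\theta sN}\|\le C_ts^{-1/2}\|f\|$. The
integral of $s_1^{-1/2}(s_2-s_1)^{-1/2}\cdots(s_k-s_{k-1})^{-1/2}$ over the
simplex is $(\pi t)^{k/2}/(k/2)!$. Hence (\ref{eq:Y}) converges in operator
norm, whatever the size of $\Phi$. The same bounds show that $Y$ depends
continuously, in operator norm, on the functions $f_l\in C([0,t];\fg)$. We put
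$T(t)=U_0(t)Y$. As $U_0(t)$ is unitary, it remains to prove (\ref{eq:ess}) for
$Y$.

For a finite-dimensional subspace $\fe\subset\fg$, let $Y_\fe$ be given by
(\ref{eq:Y}) with each $f_l(s)$ replaced by its orthogonal projection onto
$\fe$. The sets $f_l([0,t])$ are compact, so $\fe$ can be chosen to make
$\|Y-Y_\fe\|$ as small as we like. In the factorization
$$
\cK\otimes\cF(\fg)=\big(\cK\otimes\cF(\fe)\big)\otimes\cF(\fe^\perp)
$$
the projected couplings act on the first factor only. On the second factor the
exponentials in each term of (\ref{eq:Y}) multiply to $\e^{-\theta tN}$. Thus
$$
Y_\fe=S\otimes\e^{-\theta tN},
$$
where $S$ is given by the projected series on $\cK\otimes\cF(\fe)$. On that
space $\e^{-\theta sN}$ is compact for $s>0$, so $S$ is compact. The operator
$S\otimes|0\rangle\langle0|$ is then compact as well, and its distance from
$Y_\fe$ is $\e^{-\theta t}\|S\|=\e^{-\theta t}\|Y_\fe\|$. Therefore
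$\|Y_\fe\|_{\rm ess}\le\e^{-\theta t}\|Y_\fe\|$. Letting $Y_\fe\to Y$ finishes
the proof. \qed

The norm of $T(t)$ may be very large. The point of (\ref{eq:ess}) is that no
bound on it is needed.

\begin{proposition}\label{prop:abstract}
Let $\cS_1,\cS_2\subset\cD$ be such that $Z^{-1}\cS_1$ and $Z\cS_2$ have dense
linear spans in $\cK\otimes\cF(\fg)$. Suppose that
$\sup_{t\ge0}|\langle\chi,U(t)\psi\rangle|<\infty$ for each $\chi\in\cS_1$ and
$\psi\in\cS_2$. Then there are a $\gamma>0$, a finite subset $\Sigma$ of the
unit circle, and finite-rank operators $\Pi_\zeta$, $\zeta\in\Sigma$, such that
\begin{equation}\label{eq:expansion}
\Big|\langle\chi,U(k+s)\psi\rangle-\sum_{\zeta\in\Sigma}\zeta^k
\langle Z^{-1}\chi,\Pi_\zeta ZU(s)\psi\rangle\Big|\le C_{\chi,\psi}\,\e^{-\gamma k}
\end{equation}
for all $\chi,\psi\in\cD$, all $s\in[0,1]$ and all integers $k\ge0$.
\end{proposition}

{\it Proof.} Let $T=T(1)$ and let $\mu$ be its spectral radius. We have
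$T^k=T(k)$, since the two agree on $Z\cD$, and
\begin{equation}\label{eq:Tk}
\langle\chi,U(k+s)\psi\rangle=\langle Z^{-1}\chi,T^kZU(s)\psi\rangle .
\end{equation}
The vectors $ZU(s)\psi$, $0\le s\le1$, are bounded. If $\mu<1$ we can therefore
take $\Sigma=\emptyset$.

Suppose $\mu\ge1$. By (\ref{eq:ess}) and the spectral radius formula in the
Calkin algebra, $z-T$ is Fredholm for $|z|>\e^{-\theta}\mu$. By the analytic
Fredholm theorem, $(z-T)^{-1}$ is meromorphic in that region, with Riesz
projections of finite rank. So the spectrum of $T$ on the circle $|z|=\mu$ is a
nonempty finite set $\Sigma$ of poles, and the rest of the spectrum lies in a
strictly smaller disc.

For $\chi\in\cS_1$, $\psi\in\cS_2$ and $|z|>\mu$, the Neumann series and
(\ref{eq:Tk}) give
\begin{equation}\label{eq:resbound}
|\langle Z^{-1}\chi,(z-T)^{-1}Z\psi\rangle|
=\Big|\sum_{k\ge0}z^{-k-1}\langle\chi,U(k)\psi\rangle\Big|
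\le\frac{C_{\chi,\psi}}{|z|-1}.
\end{equation}
Let $\zeta\in\Sigma$. By the density assumption, the leading Laurent
coefficient of the resolvent at $\zeta$ has a nonzero matrix element between
some $Z^{-1}\chi$ and $Z\psi$. Let $z\to\zeta$ radially from outside in
(\ref{eq:resbound}). It follows that $\mu=1$ and that the pole is simple. If
$\Pi_\zeta$ are the Riesz projections, we conclude that
$\|T^k-\sum_\zeta\zeta^k\Pi_\zeta\|\le C\e^{-\gamma k}$ for some $\gamma>0$.
Inserting this in (\ref{eq:Tk}) gives (\ref{eq:expansion}). \qed

\subsection{Proof of Theorem \ref{thm:finite}}

Take $\cK=\cH_{\mathrm D}$, $\fg=\fh$, $M=L_{\mathrm D}$ and $\Phi=V$. By Lemma
\ref{lem:decay}, $V$ is a linear coupling. For $\psi\in\cD$ and $\chi$ in the
core of Proposition \ref{prop:known}, equation (\ref{eq:intpic}) gives
$\frac{\dd}{\dd t}\langle\chi,U(t)\psi\rangle=\I\langle L\chi,U(t)\psi\rangle$.
Hence $U(t)=\e^{\I tL}$ on $\cD$. This group is unitary, so Proposition
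\ref{prop:abstract} applies with $\cS_1=\cS_2=\cD$.

Let $|\zeta|=1$ and let $P_\zeta$ be the projection onto
$\ker(\e^{\I L}-\zeta)$. It is the strong Ces\`aro limit of
$\zeta^{-k}\e^{\I kL}$. From (\ref{eq:expansion}) with $s=0$ we find that
$P_\zeta=0$ for $\zeta\notin\Sigma$, and that
$$
\langle\chi,P_\zeta\psi\rangle=\langle Z^{-1}\chi,\Pi_\zeta Z\psi\rangle
\qquad(\zeta\in\Sigma,\ \chi,\psi\in\cD).
$$
The form on the right has finite rank and $\cD$ is dense, so $P_\zeta$ has
finite rank. The same is then true of $P=\sum_{\zeta}P_\zeta$. Now
(\ref{eq:expansion}) says that
$\langle\psi,\e^{\I tL}(\one-P)\psi\rangle=O(\e^{-\gamma|t|})$ for
$\psi\in\cD$; negative $t$ follow by complex conjugation. The spectral measure
of $(\one-P)\psi$ thus has an integrable Fourier transform and is absolutely
continuous. These vectors are dense in $\mathrm{Ran}(\one-P)$. \qed

\subsection{Quasi-periodic observables and asymptotic fields}

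Call $X\in\cA$ an \emph{eigenoperator} of frequency $\nu\in\R$ if
$\alpha_t(X)=\e^{\I\nu t}X$ for all $t$. Frequencies add under products and
change sign under adjoints. The span $\cN$ of all eigenoperators is therefore a
unital $*$-algebra. Since $\Psi$ is separating, $X\mapsto X\Psi$ is an injection
of $\cN$ into $\mathrm{Ran}\,P$. By Theorem \ref{thm:finite}, $\cN$ is
finite-dimensional and only finitely many frequencies occur. In particular,
\begin{equation}\label{eq:nilp}
\mbox{every eigenoperator of nonzero frequency is nilpotent.}
\end{equation}

For $A\in\cA$ consider the bounded averages
$t^{-1}\int_0^t\e^{-\I\nu s}\alpha_s(A)\,\dd s$. By the mean ergodic theorem
they converge on $\Psi$ as $t\to\infty$, and hence on the dense set $\cA'\Psi$.
They therefore converge strongly to an eigenoperator $A_\nu$ of frequency $\nu$,
and $A_\nu\Psi$ is the projection of $A\Psi$ onto $\ker(L-\nu)$. Note that
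$(A_\nu)^*=(A^*)_{-\nu}$. We write
$$
A^{\rm p}=\sum_\nu A_\nu\in\cN,\qquad A^{\rm c}=A-A^{\rm p},
$$
where the sum runs over the eigenvalues of $L$. Then $A^{\rm p}\Psi=PA\Psi$. As
$\Psi$ is cyclic and $P$ has finite rank,
\begin{equation}\label{eq:NPsi}
\cN\Psi=\mathrm{Ran}\,P .
\end{equation}
For $B'\in\cA'$ we have $\alpha_t(A^{\rm c})B'\Psi=B'\e^{\I tL}(\one-P)A\Psi$.
So Theorem \ref{thm:finite} also gives
\begin{equation}\label{eq:weakzero}
\alpha_t(A^{\rm c})\to0\quad\mbox{weakly as }t\to\pm\infty .
\end{equation}

For $f\in\fr_\theta$ define
\begin{equation}\label{eq:B}
c_j^f(s)=\im\langle f,u_sg_j\rangle,\qquad
B_t(f)=\sum_j\int_0^t\dd s\ c_j^f(s)\,\alpha_s(G_j).
\end{equation}
The operators $B_t(f)\in\cA$ are self-adjoint and real-linear in $f$. By
(\ref{eq:corr}) they have norm limits $B_\pm(f)$ as $t\to\pm\infty$. The
outgoing and incoming fields are the self-adjoint operators
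$\varphi(f)+B_\pm(f)$, with domain $\dom(\varphi(f))$.

\begin{lemma}\label{lem:asym}
Let $X\in\cN$ and $f\in\fr_\theta$. Then $X$ preserves $\dom(\varphi(f))$ and
commutes there with both $\varphi(f)+B_+(f)$ and $\varphi(f)+B_-(f)$.
\end{lemma}

{\it Proof.} Let $V_t=\e^{\I tL_0}V\e^{-\I tL_0}$. By (\ref{eq:bw}), the terms
of (\ref{eq:V}) that contain $\jf g_j$ commute with every $\varphi(u_sf)$.
Hence, on $\cD$,
$$
\I[V_t,\varphi(f)]=\sum_jc_j^f(t)\,\e^{\I tL_0}G_j\e^{-\I tL_0}.
$$
For $\psi\in\cD$ the vector $\psi(t)=\e^{\I tL_0}\e^{-\I tL}\psi$ satisfies
$\psi'(t)=-\I V_t\psi(t)$, by (\ref{eq:intpic}). Differentiating
$\langle\psi(t),\varphi(f)\psi(t)\rangle$ and integrating again, we obtain
$$
\e^{\I tL}\varphi(u_{-t}f)\e^{-\I tL}=\varphi(f)+B_t(f)
$$
on $\cD$, which is a core for both sides. By Duhamel's formula,
\begin{equation}\label{eq:Wpm}
\alpha_t(W(u_{-t}f))\longrightarrow W_\pm(f):=\e^{\I(\varphi(f)+B_\pm(f))}
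\quad\mbox{in norm as }t\to\pm\infty .
\end{equation}
In particular $W_\pm(f)\in\cA$.

Next we show that, for every $X\in\cA$,
\begin{equation}\label{eq:abelian}
[W(u_tf),X]\to0\quad\mbox{strongly as }t\to\pm\infty .
\end{equation}
For $X\in\cA_0$ this holds in norm, by the Weyl relations and (\ref{eq:corr}).
Now let $\|X\|\le1$ and $\epsilon>0$. Choose $B'\in\cA'$ with
$\|W(f)\Psi_0-B'\Psi_0\|<\epsilon$. Applying $\e^{\I tL_0}$, we see that
$W(u_tf)\Psi_0$ is within $\epsilon$ of $B_t'\Psi_0$, where
$B'_t=\e^{\I tL_0}B'\e^{-\I tL_0}\in\cA'$. So for $X_0\in\cA_0$ with
$\|X_0\|\le1$, and for all $t$,
$$
\|[W(u_tf),X-X_0]\Psi_0\|\le(1+\|B'\|)\,\|(X-X_0)\Psi_0\|+2\epsilon .
$$
By Kaplansky's density theorem we can choose $X_0$ so that the right side is
less than $3\epsilon$. Thus $[W(u_tf),X]\Psi_0\to0$. These commutators are
uniformly bounded elements of $\cA$, and $\cA'\Psi_0$ is dense, so
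(\ref{eq:abelian}) follows.

If $X$ is an eigenoperator, then $\alpha_{-t}(X)$ differs from $X$ by a phase.
Since $L\Psi=0$,
$$
\|[\alpha_t(W(u_{-t}f)),X]\Psi\|=\|[W(u_{-t}f),X]\Psi\| .
$$
By (\ref{eq:Wpm}) and (\ref{eq:abelian}) we get $[W_\pm(f),X]\Psi=0$, and
$[W_\pm(f),X]=0$ because $\Psi$ is separating. Replacing $f$ by $sf$, $s\in\R$,
we see that $X$ commutes with the unitary groups generated by
$\varphi(f)+B_\pm(f)$. This is the assertion. \qed

The next lemma takes the place of the Golden Rule condition. It is the only
point at which (\ref{eq:indep}) enters.

\begin{lemma}\label{lem:tauber}
Assume (\ref{eq:indep}). Let $y_1,\dots,y_r:\R\to\C$ be bounded measurable
functions that tend to $0$ at $-\infty$. If
$$
\sum_j\int_\R\dd s\ c_j^f(s)\,y_j(s)=0\qquad\mbox{for all }f\in\fr_\theta,
$$
then all $y_j$ vanish almost everywhere.
\end{lemma}

{\it Proof.} Put $C_{lj}(t)=\im\langle u_tg_l,g_j\rangle$. The choice
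$f=u_tg_l$ gives $\sum_jC_{lj}*y_j=0$ for every $l$. Let
$S_{lj}(\nu)=\langle\widetilde g_l(\nu),\widetilde g_j(\nu)\rangle_\fk$. Under
the transform $g\mapsto\widetilde g$ the operator $K$ becomes multiplication by
$\nu$, so
$$
\langle u_tg_l,g_j\rangle=\frac1{2\pi}\int\dd\nu\,\e^{-\I\nu t}S_{lj}(\nu).
$$
The conjugation $\jf$ is antiunitary and commutes with $u_t$. By (\ref{eq:bw}),
$$
\overline{\langle u_tg_l,g_j\rangle}
=\langle u_t\e^{-\pi K}g_l,\e^{-\pi K}g_j\rangle
=\frac1{2\pi}\int\dd\nu\,\e^{-\I\nu t}\e^{-2\pi\nu}S_{lj}(\nu).
$$
Let $D$ be the determinant of the matrix $(C_{lj})$ in the commutative
convolution algebra $L^1(\R)$. Cramer's rule gives $D*y_j=0$ for each $j$, and
$$
\widetilde D(\nu)=\int\dd t\,\e^{\I\nu t}D(t)
=\Big(\frac{1-\e^{-2\pi\nu}}{2\I}\Big)^r\det S(\nu).
$$
The $C_{lj}$ decay exponentially, so $\widetilde D$ is real analytic. By
(\ref{eq:indep}) the continuous function $\det S$ is nonzero on some interval.
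Hence the zeros of $\widetilde D$ are isolated.

Let $\phi$ be a Schwartz function whose Fourier transform has compact support.
Since $D*(\phi*y_j)=0$, the distributional Fourier transform of $\phi*y_j$ is
supported in a finite set. As $\phi*y_j$ is bounded, it is a trigonometric
polynomial. It tends to $0$ at $-\infty$, so it vanishes. Such $\phi$ are dense
in $L^1(\R)$, and therefore $y_j=0$ almost everywhere. \qed

\subsection{Proof of Theorem \ref{thm:simple}}

By (\ref{eq:NPsi}) we have to show that $\cN=\C\one$. Write
$G_{j,\nu}=(G_j)_\nu$.

\medskip
{\it Step 1: each $G_j^{\rm c}$ commutes with $\cN$.} Let $X\in\cN$ and
$f\in\fr_\theta$. By Lemma \ref{lem:asym}, $X$ commutes with
$B_+(u_tf)-B_-(u_tf)$. So for all $\chi,\psi\in\cH$ and $t\in\R$,
$$
\sum_j\int_\R\dd s\ c_j^f(s)\,\langle\chi,[\alpha_{s+t}(G_j),X]\psi\rangle=0 .
$$
Insert $G_j=G_j^{\rm p}+G_j^{\rm c}$. The $G_j^{\rm p}$ contribute a
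trigonometric polynomial in $t$. The contribution of the $G_j^{\rm c}$ tends to
zero as $t\to\infty$, by (\ref{eq:weakzero}) and dominated convergence. Both
contributions must then vanish identically. We may thus apply Lemma
\ref{lem:tauber} to the continuous functions
$y_j(s)=\langle\chi,[\alpha_s(G_j^{\rm c}),X]\psi\rangle$, and we obtain
\begin{equation}\label{eq:step1}
[\alpha_s(G_j^{\rm c}),X]=0\qquad(s\in\R,\ X\in\cN).
\end{equation}

{\it Step 2: the $G_j^{\rm p}$ are invariant and commute with each other.} The
part of $B_+(f)$ that comes from the $G_j^{\rm p}$ is
$$
b(f)=\sum_{j,\nu}\ell_{j,\nu}(f)\,G_{j,\nu},\qquad
\ell_{j,\nu}(f)=\int_0^\infty\dd s\ c_j^f(s)\,\e^{\I\nu s}.
$$
This is a self-adjoint element of $\cN$. By Lemma \ref{lem:asym} and
(\ref{eq:step1}), every element of $\cN$ commutes with $\varphi(f)+b(f)$. In
particular $b(f)$ does, so $W(f)=\e^{\I(\varphi(f)+b(f))}\e^{-\I b(f)}$ and
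\begin{equation}\label{eq:inner}
W(f)XW(f)^*=\e^{-\I b(f)}X\e^{\I b(f)}\qquad(X\in\cN,\ f\in\fr_\theta).
\end{equation}
Weyl operators commute up to a phase, so conjugation by $W(sf)$ commutes with
conjugation by $W(s'f')$. Differentiating in $s$ and $s'$ at zero and using
(\ref{eq:inner}), we find that $[b(f),b(f')]$ lies in the centre of $\cN$. Now
$\cN$ is a finite direct sum of matrix algebras. In each summand this
commutator is a multiple of the identity and has trace zero. Hence
$$
[b(f),b(f')]=0\qquad(f,f'\in\fr_\theta).
$$

The finitely many functions $\ell_{j,\nu}:\fr_\theta\to\C$ are linearly
independent over $\C$. Indeed, suppose $\sum z_{j,\nu}\ell_{j,\nu}=0$. Apply
Lemma \ref{lem:tauber} to the functions $y_j$ that equal
$\sum_\nu z_{j,\nu}\e^{\I\nu s}$ for $s>0$ and vanish for $s\le0$. It shows
that all $z_{j,\nu}$ are zero. The vectors $(\ell_{j,\nu}(f))_{j,\nu}$
therefore span the whole coordinate space, and each $G_{j,\nu}$ is a complex
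linear combination of operators $b(f)$.

It follows that all the $G_{j,\nu}$ commute with each other. Since
$G_{j,\nu}^*=G_{j,-\nu}$, they are normal. By (\ref{eq:nilp}), $G_{j,\nu}=0$ for
$\nu\ne0$. Thus $G_j^{\rm p}=G_{j,0}$.

\medskip
{\it Step 3: use of (i).} We claim that an $\alpha_t$-invariant $X\in\cA$ which
commutes with all $W(f)$, $f\in\fr_\theta$, and with all $G_j$ is a scalar.
These Weyl operators generate the factor $\Ar$, because $\fr_\theta$ is dense
in $\fr$. So $X\in\Ad$, and $X$ commutes with $V$. Differentiating
$\alpha_t(X)=X$ at $t=0$ between vectors of $\cD$, by means of
(\ref{eq:intpic}), gives $[\HD,X]=0$. The claim now follows from (i).

Apply the claim first to $X=G_l^{\rm p}$. By Step 2 this operator is invariant
and commutes with all $b(f)$, hence with all $W(f)$ by (\ref{eq:inner}). By
Steps 1 and 2 it commutes with all $G_j=G_j^{\rm c}+G_j^{\rm p}$. So every
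$G_l^{\rm p}$ is a scalar, and so is every $b(f)$.

Now (\ref{eq:inner}) and (\ref{eq:step1}) show that all of $\cN$ commutes with
the $W(f)$ and the $G_j$. By the claim, every eigenoperator of frequency zero is
a scalar. If $X$ has nonzero frequency, then $X^*X$ has frequency zero, so $X$
is a multiple of an isometry. It is nilpotent by (\ref{eq:nilp}), and hence
$X=0$. Thus $\cN=\C\one$. \qed

\section{Proof of Proposition \ref{prop:rate}}\label{s:rate}

An expectation $\langle\psi,\e^{\I tL}A\e^{-\I tL}\psi\rangle$ contains two
propagators. We rewrite it as a matrix element of a single group of the form
(\ref{eq:dyson}), by regarding the Wick symbol \cite{Be} of an observable as a
vector in a larger Fock space.

For a one-particle vector $p$ let
$\varepsilon(p)=\sum_kp^{\otimes k}/\sqrt{k!}$. Recall that
$\langle\varepsilon(p),\varepsilon(q)\rangle=\e^{\langle p,q\rangle}$ and
\begin{equation}\label{eq:expvec}
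a(g)\varepsilon(p)=\langle g,p\rangle\varepsilon(p),\qquad
a^\dagger(g)\varepsilon(p)=\partial_s\varepsilon(p+sg)|_{s=0},
\end{equation}
with $s$ real. A bar denotes pointwise complex conjugation in $\fh$. It commutes
with $u_t$ and with $\e^{\pm\theta\varkappa}$.

We use Section \ref{s:deform} with $\fg=\fh\oplus\fh$ and with
$\cK=\cB(\cH_{\mathrm D})$, carrying the Hilbert--Schmidt scalar product. The
objects belonging to this choice are marked by $\sharp$. The \emph{symbols} of a
continuous operator $X$ on $\cD$ and of a vector $\xi\in\cD^\sharp$ are the
$\cK$-valued functions
$$
X(p,q)=\e^{-\langle p,q\rangle}\langle\varepsilon(p),X\varepsilon(q)\rangle,\qquad
\xi(p,q)=\langle\varepsilon(p\oplus\overline q),\xi\rangle
\qquad(p,q\in\fh_\theta),
$$
where the scalar products are taken in the Fock factor only. We write
$X\sim\xi$ if the two symbols agree. For $B\in\cK$ and $f\in\fh_\theta$, normal
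ordering gives
\begin{equation}\label{eq:weylsymbol}
B\otimes W(f)\ \sim\ \xi_{B,f}:=\e^{-\|f\|^2/4}\,B\otimes
\varepsilon\big(\I\,2^{-1/2}(f\oplus\overline f)\big).
\end{equation}

Suppose $X\sim\xi$ and $g\in\fh_\theta$. By (\ref{eq:expvec}), the symbols of
$\sqrt2\,\varphi(g)X$ and $\sqrt2\,X\varphi(g)$ are, respectively,
\begin{align*}
&\big(\langle p,g\rangle+\langle g,q\rangle\big)X(p,q)+\partial_sX(p+sg,q)|_{s=0},\\
&\big(\langle p,g\rangle+\langle g,q\rangle\big)X(p,q)+\partial_sX(p,q+sg)|_{s=0}.
\end{align*}
Using (\ref{eq:expvec}) in $\cF(\fh\oplus\fh)$, we can express this as
\begin{align*}
\sqrt2\,\varphi(g)X&\ \sim\ \big(a^\dagger(g\oplus\overline g)+a(g\oplus0)\big)\xi,\\
\sqrt2\,X\varphi(g)&\ \sim\ \big(a^\dagger(g\oplus\overline g)+a(0\oplus\overline g)\big)\xi .
\end{align*}
Left and right multiplication by a matrix act on the factor $\cK$ alone. In view
of (\ref{eq:V}), there is therefore a linear coupling $\Phi^\sharp$ such that
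$X\sim\xi$ implies $[V,X]\sim\Phi^\sharp\xi$. The operator
$M^\sharp=[L_{\mathrm D},\,\cdot\,]$ is Hermitian on $\cK$, and $X\sim\xi$ also
implies $\e^{\I tL_0}X\e^{-\I tL_0}\sim U_0^\sharp(t)\xi$.

Let $X=B\otimes W(f)$. Multiplying the Dyson series of $\e^{\I tL}$ and
$\e^{-\I tL}$ gives the usual expansion
$$
\e^{\I tL}X\e^{-\I tL}=\sum_{k\ge0}\I^k\int_{0<s_1<\dots<s_k<t}\!\!\dd^ks\ \,
\e^{\I tL_0}\big[V_{-s_k},\dots[V_{-s_1},X]\dots\big]\e^{-\I tL_0},
$$
with $V_s=\e^{\I sL_0}V\e^{-\I sL_0}$ as before. It converges absolutely on
$\cD$: by (\ref{eq:Nbound}), the $k$-th integrand applied to a fixed vector is
$O(C^k\sqrt{k!})$ in each of the norms of $\cD$. Comparing symbols term by term
with (\ref{eq:dyson}), we obtain
\begin{equation}\label{eq:heis}
\e^{\I tL}(B\otimes W(f))\e^{-\I tL}\ \sim\ U^\sharp(t)\xi_{B,f}.
\end{equation}

We now check the hypotheses of Proposition \ref{prop:abstract} for
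$$
\cS_1=\{B\otimes\varepsilon(p\oplus\overline q):B\in\cK,\ p,q\in\fh_\theta\},\qquad
\cS_2=\{\xi_{B,f}:B\in\cK,\ f\in\fh_\theta\}.
$$
Here $f$ is not restricted to the wedge. The operator in (\ref{eq:heis}) has
norm $\|B\|$, so the matrix elements of $U^\sharp(t)$ between $\cS_1$ and
$\cS_2$ are bounded in $t$. For the density condition, note that the
exponential vectors over a real-linear subspace have dense span whenever that
subspace has dense complex span. Indeed, differentiation at $0$ produces all
symmetric tensor products of its elements. This applies to
$(Z^\sharp)^{-1}\cS_1$. It applies to $Z^\sharp\cS_2$ as well, since the
complex span of the vectors $f\oplus\overline f$ is
$\fh_\theta\oplus\fh_\theta$. Hence (\ref{eq:expansion}) holds for $U^\sharp$,
with some $\gamma>0$.

Finally, let $\psi\in\cE$ and $A\in\cA_0$. By Lemma \ref{lem:decay}, $\psi$ is a
finite sum of vectors $\eta\otimes\varepsilon(p)$ with $p\in\fh_\theta$, and $A$
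is a finite sum of operators of the form (\ref{eq:weylsymbol}). By
(\ref{eq:heis}) there are $\chi,\xi\in\cD^\sharp$ such that
$\langle\psi,\alpha_t(A)\psi\rangle=\langle\chi,U^\sharp(t)\xi\rangle$ for all
$t\ge0$. Therefore
$$
\langle\psi,\alpha_{k+s}(A)\psi\rangle
=\sum_{\zeta\in\Sigma^\sharp}\zeta^kw_\zeta(s)+O(\e^{-\gamma k}),
$$
uniformly in $s\in[0,1]$, with certain coefficients $w_\zeta(s)$. Suppose that
$\langle\psi,\alpha_t(A)\psi\rangle$ has a limit as $t\to\infty$. For each $s$
the finite sum is an almost periodic sequence in $k$ that converges to this
limit, so it equals the limit for every $k$. This proves Proposition
\ref{prop:rate} and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
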